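\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\bm}{{\mathbf m}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Quasi-isometries of Associahedral Tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Davis, Januszkiewicz and Scott attached ``mock reflection groups'' to
certain tilings of $\bbR^n$ by associahedra, and asked for their
classification up to commensurability and up to quasi-isometry. We give
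both classifications in every dimension, and they coincide. There is one
class in each dimension $n\leq4$, and there are
$n+\lfloor(n-5)^2/4\rfloor$ classes in dimension $n\geq5$. The main step
is a description of all quasi-isometries between associahedral tilings of
dimension at least $4$. We also show that the cactus group $J_k$ is
quasi-isometrically rigid if and only if $k\neq5$, and that it is
quasi-isometric to a Coxeter group if and only if $k\leq6$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$ and $N=n+3$. Consider a simply connected $n$-manifold cut
into copies of the associahedron which meet like the orthants of $\bbR^n$.
The dual cell structure is a CAT($0$) cubical complex $X$ with the first
of the following two properties.
\begin{enumerate}
\item[(1)] The link of each vertex is the complex of noncrossing diagonals
of an $N$-gon.
\item[(2)] Opposite edges of each square have the same type.
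\end{enumerate}
Here a diagonal, or the corresponding edge, has \emph{type $k$} if it
separates $k$ sides of the polygon from the other $N-k$, with $k\leq N-k$.
A simply connected cubical complex with both properties will be called an
\emph{associahedral tiling}. No group of symmetries is assumed.

The main examples come from the blow-ups of Davis, Januszkiewicz and Scott
\cite{DJS}. To each suitable Schl\"afli symbol $\bm=(m_1,\ldots,m_n)$ they
associate a tiling $X(\bm)$ and a mock reflection group $A(\bm)$ which is
simply transitive on its vertices. The group $A(2,\ldots,2)$ is the
right-angled Coxeter group of the associahedron. At the other extreme,
$X(3,\ldots,3)$ is the universal cover of the real moduli space
$\overline{\mathcal M}_{0,N}(\bbR)$, and $A(3,\ldots,3)$ has index two in
the cactus group $J_{n+2}$.

In \cite{DJS} the tilings $X(\bm)$ are classified up to isomorphism when
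$n\leq4$ or the symbol is irreducible, and the groups are shown to be
mutually quasi-isometric in each dimension $n\leq3$. Question 8.5.11 of
that paper asks when the groups are commensurable and when they are
quasi-isometric. The later results that we know of concern cactus groups.
Genevois \cite{G} observed that they are distinguished from one another by
dimension. Kim and Kim \cite{KK} found the maximal rank of an abelian
subgroup of the cactus group of a finite Coxeter system, and showed that
such a group is not quasi-isometric to a right-angled Artin group unless it
is virtually abelian.

We answer the question by determining the quasi-isometries themselves. A
hyperplane of type $3$ has a line as a direct factor, so one can cut $X$
along it and reglue by a translation of that line. We call this
\emph{shearing}. Our results are as follows.
\begin{enumerate}
\item[(a)] For $n\geq4$, every quasi-isometry between associahedral
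tilings is at bounded distance from a unique map consisting of a bounded
shearing followed by an isomorphism (Theorem~\ref{thm:rigid}).
\item[(b)] In each dimension $n\leq4$ the groups $A(\bm)$ are all
commensurable. For $n\geq5$, two of them are quasi-isometric if and only if
they are commensurable. A complete invariant is the unordered list of
lengths $\geq2$ of the maximal runs of $3$'s in $\bm$
(Theorems~\ref{thm:low} and \ref{thm:class}).
\item[(c)] For $n\geq4$, the group $A(\bm)$ is \emph{quasi-isometrically
rigid}: any finitely generated group quasi-isometric to it becomes
commensurable with it after division by a finite normal subgroup. For
$n=3$ this is false (Theorems~\ref{thm:groups} and \ref{thm:three}).
\item[(d)] The cactus groups $J_5$ and $J_6$ are commensurable with
right-angled Coxeter groups. For $k\geq7$, no Coxeter group is
quasi-isometric to $J_k$ (Theorem~\ref{thm:low} and
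Corollary~\ref{cor:cox}).
\end{enumerate}
For an arbitrary associahedral tiling of dimension $n\geq4$, we show that
a group quasi-isometric to it acts properly and cocompactly on one of its
shearings (Theorem~\ref{thm:action}). We do not know whether, for $n\geq5$,
quasi-isometry implies commensurability for all cocompact associahedral
tilings.

The proof of (a) occupies Sections~\ref{s:qi} and \ref{s:rigid}. Its main
external ingredient is the quasiflats theorem of Behrstock, Hagen and Sisto
\cite{BHS2}. Its plan follows Bowditch's work on the Weil--Petersson metric
\cite{B2,B3}, with diagonals of a polygon in place of curves on a punctured
sphere. The hyperplanes that split as products are recognized coarsely, and
the rest of the structure is recovered combinatorially. (See \cite{BBP} for
general results on recognizing flats in cubical complexes.) Shearing has no
counterpart for the Weil--Petersson metric. It is analogous to the shear
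maps along the tori of a $3$-manifold used by Behrstock and Neumann
\cite{BN}, except that our hyperplanes cross one another.

\section{Hyperplanes of an associahedral tiling}

\subsection{Labels}
For a convex polygon $Q$, let $L(Q)$ be its complex of noncrossing
diagonals. Crossing diagonals will be said to \emph{overlap}, and
noncrossing ones to be \emph{compatible}. The word ``cross'' is reserved
for hyperplanes. If $Q$ has at least five vertices, then $\Aut L(Q)$ is the
dihedral group of $Q$ \cite[Lemma 8.2.1]{DJS}. Hence each vertex $x$ of an
associahedral tiling $X$ has a well-defined $N$-gon $P_x$, whose diagonals
are the edges at $x$. Diagonals, edges and hyperplanes are \emph{short} if
they have type $2$, and \emph{long} otherwise.

Let $xy$ be an edge, with diagonal $d$. Its link is $L(Q_1)*L(Q_2)$, where
$Q_1,Q_2$ are the pieces into which $d$ cuts $P_x$. It is also the
corresponding join for $P_y$. The resulting identification $j$ is the
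\emph{gluing isomorphism} of \cite{DJS}. The overlap graph of each piece is
connected, so $j$ matches the pieces. By (2) it preserves types.

On a piece with at least four vertices, $j$ is induced by a unique
isomorphism of polygons taking $d$ to $d$. This is clear for a
quadrilateral. In a larger piece, $d$ is the only side that does not belong
to a pair of consecutive sides cut off by a short diagonal of $P_x$, so it
is preserved. If one piece is a triangle, we map it so as to agree along
$d$ with the other piece. The two maps together \emph{transport} the
oriented sides of $P_x$ to those of $P_y$. Call the edge \emph{twisted} if
they disagree along $d$, or equivalently, if $j$ does not extend to an
isomorphism $L(P_x)\to L(P_y)$. Short edges are untwisted.

\begin{lemma}\label{lem:transport}
Transport around a closed edge path is trivial. Opposite edges of a square
are both twisted or both untwisted.
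\end{lemma}

\begin{proof}
It suffices to consider a square. Its diagonals $d,e$ cut the polygon into
pieces $A,B,C$, with $A\cap B=d$ and $B\cap C=e$. Transport around the
square is a symmetry of each piece which fixes its diagonals, as well as
whichever of $d,e$ are among its sides. So it is trivial on $B$, and on $A$
unless $A$ is a triangle. If $A$ is a triangle, then $A\cup B$ is
transported as a single polygon at each step, and the symmetry is again
trivial. The same holds for $C$. Finally, the attachment of $A$ to $B$ is
reversed exactly at the twisted $d$-edges, so their number is even.
\end{proof}

Label the sides of one polygon by $E=\{1,\ldots,N\}$ and transport the
labels. Passing through an untwisted hyperplane leaves the labeled polygon
unchanged. Passing through a twisted one reverses one of the two pieces.
(This is Devadoss's twist \cite{De}.) Each hyperplane is labeled by a
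\emph{split}, that is, a partition $I|I^c$ of $E$ into two \emph{halves}
with at least two elements each. Two splits \emph{overlap} if all four
intersections of their halves are nonempty, and are \emph{compatible}
otherwise. For cactus groups these labels appear in \cite{M,G}.

The group $\Aut(X)$ permutes the labels through a homomorphism to $S_N$. An
automorphism which fixes a vertex and the labels is trivial. So $\Aut(X)$
acts properly, and every cocompact subgroup has finite index.

\subsection{Convex subcomplexes}
We use the following standard facts (see \cite{BHS1,CS}).
\begin{itemize}
\item Convex subcomplexes have the Helly property. Consequently, the edge
distance from a vertex to a nonempty finite intersection of them is at most
the sum of the distances to each.
\item The gate projection of a convex subcomplex $Y'$ to another one $Y$ is
crossed exactly by the hyperplanes that cross both. These cross every
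hyperplane that separates $Y$ from $Y'$.
\item A convex subcomplex is a product of finitely many \emph{irreducible}
ones. These correspond to the classes of its hyperplanes under the
equivalence relation generated by disjointness.
\end{itemize}
A hyperplane is \emph{at $x$} if its carrier contains the vertex $x$.
Crossing hyperplanes have distinct compatible labels. Disjoint hyperplanes
which are separated by no third are at a common vertex, so their labels
overlap.

For a set $\Lambda$ of splits, let $X(x,\Lambda)$ be the subcomplex spanned
by the vertices that can be reached from $x$ along edges labeled in
$\Lambda$. It is locally convex, hence convex. If $\Lambda$ is the disjoint
union of two mutually compatible sets, then $X(x,\Lambda)$ splits
accordingly as a product.

\begin{lemma}\label{lem:diverge}
If $H\neq K$ are hyperplanes and $H$ meets a halfspace of $K$, then $H$
contains points of that halfspace arbitrarily far from $K$.
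\end{lemma}

\begin{proof}
Since $H$ is a CAT($0$) manifold, its geodesics extend to lines
\cite[II.5.12]{BH}. If $H$ crosses $K$, extend a segment perpendicular to
$K$ and use convexity of the distance to $K$.

Suppose that $H$ is disjoint from $K$ and lies in a bounded neighborhood of
it. By the first case, every hyperplane crossing $H$ crosses $K$, and hence
every hyperplane between them. So we may assume that $H$ and $K$ are at a
common vertex, with overlapping diagonals $d$ and $e$. One endpoint of $e$
lies in a piece of $d$ that is not a triangle. The short diagonal cutting
off this endpoint differs from $d$, is compatible with $d$, and overlaps
$e$. This is a contradiction.
\end{proof}

\subsection{Factors}
Let $Q$ be the convex hull of at least four vertices of $P_x$. These
vertices determine a partition $\Pi$ of $E$ into intervals. Let
$\Lambda(\Pi)$ be the set of splits each of whose halves is a union of at
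least two parts. Let $\Lambda^\perp(\Pi)$ be the set of splits with a half
contained in a part. Put
\[F(x,Q)=X(x,\Lambda(\Pi)),\qquad
R(x,Q)=X(x,\Lambda(\Pi)\cup\Lambda^\perp(\Pi)).\]
We call $F(x,Q)$ a \emph{factor}. It is a direct factor of its
\emph{region} $R(x,Q)$. Two factors are \emph{parallel} if they have the
same partition and region.

The parts of $\Pi$ are intervals at every vertex of the region, so all
links of $F(x,Q)$ are copies of $L(Q)$. If $Q$ is a quadrilateral, the
factor is a \emph{line}. If $Q$ is a pentagon, the factor is dual to the
right-angled pentagonal tiling of $\bbH^2$, and we call it a \emph{plane}.
The carrier of a hyperplane is the product of an edge with the factors of
its two pieces, a triangle contributing a point.

\begin{lemma}\label{lem:span}
Let $Y$ be an irreducible convex subcomplex with at least two hyperplanes,
and let $\Pi(Y)$ be the common refinement of its labels.
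\begin{enumerate}
\item[(i)] $Y$ lies in a factor with partition $\Pi(Y)$.
\item[(ii)] A split compatible with all labels of $Y$ lies in
$\Lambda^\perp(\Pi(Y))$.
\item[(iii)] If $Y_1\times Y_2$ is a convex product of two such complexes,
then at each of its vertices the two subpolygons lie on opposite sides of a
long diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
Some vertex of $Y$ has two edges in $Y$ with overlapping labels. Their
common refinement $\Pi$ has four parts, which are intervals at that vertex,
and $\Pi$ satisfies the conclusion of (ii).

Suppose $Y$ leaves the corresponding region. Then at some vertex of the
region there is an edge of $Y$ with label
$\tau\notin\Lambda(\Pi)\cup\Lambda^\perp(\Pi)$. Neither half of $\tau$ lies
in a part. So the common refinement of $\Pi$ and $\tau$ consists of
intervals at this vertex, and it is strictly finer than $\Pi$. If a split
is compatible with $\tau$ and has a half $I$ in a part of $\Pi$, then $I$
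contains neither half of $\tau$, so it lies in one of them. Thus the
conclusion of (ii) persists for the refinement.

After finitely many refinements $Y$ lies in the region. It is irreducible
and has labels in $\Lambda(\Pi)$, so it lies in a factor with partition
$\Pi$, and $\Pi=\Pi(Y)$. This proves (i) and (ii).

In (iii), each label of $Y_2$ has a half in a part of $\Pi(Y_1)$. By
irreducibility it is always the same part, and this part gives the required
diagonal.
\end{proof}

\begin{lemma}\label{lem:parallel}
Let each of $F,F'$ be a line or a plane, and let $\cK$ be an infinite set
of hyperplanes crossing both. If $F,F'$ are not parallel, then one of them
is a plane and infinitely many members of $\cK$ cross a single line.
\end{lemma}

\begin{proof}
The projection of $F'$ to $F$ has an irreducible direct factor $Y$ crossed
by infinitely many members of $\cK$. The partitions of $F$ and $F'$ both
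refine $\Pi(Y)$. If both equal $\Pi(Y)$, then by Lemma~\ref{lem:span}(ii)
the hyperplanes separating $F$ from $F'$ have labels in
$\Lambda^\perp(\Pi(Y))$, so $F$ and $F'$ are parallel. Otherwise one of
them is a plane, $\Pi(Y)$ has four parts, and $Y$ lies in a line.
\end{proof}

\section{Shearing}

\subsection{The complex $X^u$}
Suppose $n\geq3$ and $H$ has type $3$. Its \emph{triple} is the half of its
label with three elements. (For $n=3$, take the half containing $1$.) Its
carrier is $[0,1]\times\ell_H\times Z_H$, where $\ell_H$ is a line. If the
triple is $a,b,c$ in this order, then the edges of $\ell_H$ are short, with
labels alternately $\{a,b\}$ and $\{b,c\}$. Identify the vertices of
$\ell_H$ with $\bbZ$.

Let $u$ be an integer-valued function on the hyperplanes of type $3$. For
each $H$, replace the edges dual to $H$ by edges joining $(0,t,z)$ to
$(1,t+u(H),z)$. Let $X^u$ be the cubical complex spanned by the new graph.

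\begin{lemma}\label{lem:shear}
$X^u$ is an associahedral tiling. Its long hyperplanes define the same
partitions of the vertex set as those of $X$. Such a hyperplane changes
from twisted to untwisted, or conversely, exactly when it has type $3$ and
$u$ is odd on it. If $u$ is bounded, the identity on vertices is
bilipschitz.
\end{lemma}

\begin{proof}
Suppose first that $u$ is supported on one hyperplane $H$. Then $X^u$ is
obtained by cutting along $H$ and regluing by a type-preserving
automorphism of $H$. So it is simply connected and satisfies (1) and (2).

A long hyperplane $K$ that crosses $H$ meets it in the product of $\ell_H$
with a hyperplane of $Z_H$, and the translation preserves this product.
Hence $K$ keeps its halfspaces and its gluing isomorphisms, and also its
coordinate on $\ell_K$ if it has type $3$. The gluing isomorphism across
$H$ is composed with the $u(H)$th power of the transposition of the two
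diagonals of the quadrilateral. This proves the lemma for one hyperplane,
and by iteration for finitely many.

In general, each ball in $X^u$ coincides with the corresponding ball for a
finitely supported function. The last assertion is clear.
\end{proof}

\begin{definition}
A \emph{shear isomorphism} $X\to X'$ is a bijection of vertex sets which is
an isomorphism $X^u\to X'$ for some $u$. It is \emph{bounded} if $u$ is.
\end{definition}

Since $(X^u)^v=X^{u+v}$, compositions and inverses of shear isomorphisms
are shear isomorphisms.

\subsection{Equivariant shearing}

\begin{lemma}\label{lem:equiv}
Let $G\leq\Aut(X)$ preserve a set $\cK$ of hyperplanes of type $3$. There
is a function $u$, equal to $\pm1$ on $\cK$ and to $0$ elsewhere, such that
a subgroup of finite index in $G$ acts on $X^u$ by automorphisms.
\end{lemma}

\begin{proof}
For each split $\sigma$, let $\chi_\sigma(x)\in\bbZ_2$ count the
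hyperplanes labeled $\sigma$ between $x$ and a base vertex. A
label-preserving automorphism changes each $\chi_\sigma$ by a constant. So
a subgroup $G_0$ of finite index preserves the labels and all the
$\chi_\sigma$.

On the carrier of $H$, the function for the label of $H$ detects the side
of $H$, and those for $\{a,b\}$ and $\{b,c\}$ together detect $t$ modulo
$4$. Thus the stabilizer of $H$ in $G_0$ preserves both the sides of $H$
and the orientation of $\ell_H$. We may therefore shear one hyperplane in
each $G_0$-orbit of $\cK$ by one step and extend equivariantly.
\end{proof}

\begin{theorem}\label{thm:low}
Let $n\leq4$. Every cocompact group of automorphisms of an $n$-dimensional
associahedral tiling is commensurable with the right-angled Coxeter group
of the associahedron.
\end{theorem}

\begin{proof}
Since $N\leq7$, all twisted hyperplanes have type $3$. By
Lemma~\ref{lem:equiv}, a subgroup of finite index acts cocompactly on a
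tiling with no twisted hyperplanes. There the labeled polygon is constant,
so that tiling is the Davis complex of the Coxeter group.
\end{proof}

In particular, the nine $4$-dimensional tilings of
\cite[Theorem 8.5.8]{DJS} give a single commensurability class.

\section{Quasi-isometries and long hyperplanes}\label{s:qi}

In this section and the next, $n\geq4$ and $f:X\to X'$ is a quasi-isometry
of associahedral tilings. They have the same dimension, since coarse
cohomology detects the dimension of a uniformly contractible manifold. A
bound is \emph{uniform} if it depends only on $X$, $X'$ and the constants
of $f$. We write $Y\sim Y'$ if $Y$ and $Y'$ are at finite Hausdorff
distance.

\subsection{Blocks and quasiflats}
Put $\nu=\lfloor(N-2)/2\rfloor$. This is the largest number of subpolygons
of an $N$-gon with disjoint interiors, none a triangle. (For cactus groups
it is the rank found in \cite{KK}.) A \emph{block} is a product
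\[S=F(x,Q_1)\times\cdots\times F(x,Q_\nu),\]
where the $Q_i$ form a dissection of $P_x$ without triangles. If $N$ is
even, all its factors are lines. If $N$ is odd, exactly one is a plane. The
\emph{core} of $S$ is the product of its line factors. A \emph{standard
orthant} is a product of geodesic edge rays, one in each factor of a block.

\begin{lemma}\label{lem:quasiflat}
Every quasi-isometrically embedded $\bbR^\nu$ in $X$ is at finite Hausdorff
distance from a finite union of standard orthants. Compact subsets of
asymptotic cones of $X$ have dimension at most $\nu$.
\end{lemma}

\begin{proof}
We use the following results. Suppose a CAT($0$) cubical complex has a
factor system in the sense of \cite[\S8]{BHS1}, and $\nu$ is the largest
dimension of an $\ell^1$-isometrically embedded cubical orthant. Then each
$\nu$-dimensional quasiflat is at finite Hausdorff distance from a finite
union of such $\nu$-orthants \cite[Corollary E]{BHS2}. If moreover every
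convex product of $\nu+1$ complexes has a uniformly bounded factor, then
the complex is coarse median of rank at most $\nu$ \cite[\S2]{BHS2}. This
implies the bound on dimension \cite[Theorems 2.2 and 2.3]{B1}.

The complexes $X(x,\Lambda)$ form a factor system. Indeed, boundedly many
contain each vertex. They include $X$ and the two sides of each carrier,
which by Lemma~\ref{lem:diverge} have no other parallel copies. The
projection of $X(x',\Lambda')$ to $X(x,\Lambda)$ has the form
$X(y,\Lambda'')$, where $\Lambda''$ consists of the splits in
$\Lambda\cap\Lambda'$ that are compatible with, and distinct from, the
labels of all separating hyperplanes.

By Lemma~\ref{lem:span}(iii), a convex subcomplex has at most $\nu$
irreducible direct factors other than edges. So in a convex product of
$\nu+1$ complexes one is a cube. The convex hull of a cubical orthant is
the product of the hulls of its axes. Hence an orthant has dimension at
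most $\nu$, and when equality holds the hull of each axis is the product of
a cube with a subcomplex of a factor $F(x,Q_i)$. Either the $Q_i$ dissect
$P_x$, or they are quadrilaterals and one triangle is left over. In the
second case add the triangle to an adjacent $Q_i$. Projecting away the
cubes gives a standard orthant.
\end{proof}

The next lemma is an instance of a standard principle for quasiflats of
maximal dimension (compare \cite{KL}).

\begin{lemma}\label{lem:uniform}
If a $\nu$-dimensional quasiflat in $X$ lies in a bounded neighborhood of a
convex subcomplex, then it lies in a neighborhood whose radius depends only
on $X$ and the constants of the quasiflat.
\end{lemma}

\begin{proof}
Otherwise, rescale a sequence of counterexamples by the supremum of the
distance, and base them at points where this is nearly attained. In an
asymptotic cone of the CAT($0$) metric we obtain a closed convex set $C$
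and a bilipschitz embedding $\phi$ of $\bbR^\nu$ in the $1$-neighborhood of
$C$, with $\phi(0)\notin C$.

Let $D$ be a large ball about $0$, and let $h$ be the geodesic homotopy
from $\phi|_D$ to its projection to $C$. The compact set
$K_0=h(\partial D\times[0,1]\cup D\times\{1\})$ misses $\phi(0)$.
Collapsing everything outside the image of a small ball about $0$ gives a
map $K_0\cup\phi(D)\to S^\nu$. It extends over $h(D\times[0,1])$, because
this set has dimension at most $\nu$. Composing with $h$ gives a map
$D\times[0,1]\to S^\nu$ of degree $\pm1$ on the boundary, which is
impossible.
\end{proof}

A standard orthant is \emph{generic} unless it has a ray in a plane which
shares infinitely many hyperplanes with some line of $X$. The hyperplanes
of a line that cross a plane are nested, so they accumulate at no more than
two points of its boundary circle. Hence there are only countably many
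nongeneric orthants up to $\sim$.

\begin{lemma}\label{lem:generic}
Let $O\subset S$ and $O'\subset S'$ be generic orthants in blocks with
$S\not\sim S'$. For each $c$, the set of vertices of $O$ within $c$ of $O'$
has growth at most $r^{\nu-2}$.
\end{lemma}

\begin{proof}
If the $i$th coordinate is unbounded on this set, then infinitely many
hyperplanes of the $i$th ray of $O$ cross $O'$, and so infinitely many
cross one of its rays. By Lemma~\ref{lem:parallel} and genericity, the
$i$th factor of $S$ is parallel to a factor of $S'$.

Suppose this happens for $\nu-1$ indices, say for $i<\nu$. Then $S'$ lies
in $\bigcap_{i<\nu}R(x,Q_i)$. An edge of this intersection is a diagonal or
a side of one of the pieces $Q_1,\ldots,Q_\nu$. So the intersection is the
product of $S$ with a cube, and $S'$ is a parallel copy of $S$, contrary to
assumption. Thus at most $\nu-2$ coordinates are unbounded.
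\end{proof}

\subsection{Images of blocks}

\begin{proposition}\label{prop:block}
For each block $S$ of $X$ there is a block $S'$ of $X'$ such that $f(S)$
lies in a uniform neighborhood of $S'$, and $f$ maps the core of $S$ into a
bounded neighborhood of the core of $S'$.
\end{proposition}

\begin{proof}
We first claim that if a quasiflat is at finite Hausdorff distance from a
finite union of generic orthants, then their blocks are all equivalent
under $\sim$. If not, divide the orthants into one equivalence class and
the rest, and color each point of $\bbZ^\nu$ according to the family nearer
its image. By Lemma~\ref{lem:generic}, each color occupies a definite
proportion of $[-r,r]^\nu$ for large $r$, while only $O(r^{\nu-2})$ edges
there join different colors. This contradicts the isoperimetric inequality
in a box. For $N$ even, the proposition now follows from
Lemmas~\ref{lem:quasiflat} and \ref{lem:uniform}.

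Let $N$ be odd, and write $S=B\times F$ with $B$ the core. For each
bi-infinite geodesic $\gamma$ in $F$, choose orthants for
$f(B\times\gamma)$ as in Lemma~\ref{lem:quasiflat}. If two geodesics have
no common endpoint, then the coarse intersection of their flats has growth
$r^{\nu-1}$. So, up to $\sim$,
\[(*)\qquad\text{geodesics with no common endpoint have no common
orthant.}\]
For each class of nongeneric orthants that occurs, pick one geodesic for
which it occurs and discard its two endpoints. Call a geodesic \emph{good}
if neither endpoint is among these countably many points. By $(*)$, the
orthants of a good geodesic are generic, so by the claim they lie near a
single block.

By Lemma~\ref{lem:generic}, good geodesics with a common endpoint give
equivalent blocks. Hence one block $S'=B'\times F'$ serves for all good
geodesics. These pass uniformly close to every point of $F$, so
Lemma~\ref{lem:uniform} gives the first assertion.

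Suppose the projection of $f(B)$ to $F'$ accumulates at a point
$\xi\in\partial F'$. Then every good geodesic has an orthant whose ray in
$F'$ ends at $\xi$. There are only $2^{\nu-1}$ such orthants up to $\sim$,
contradicting $(*)$. So this projection is bounded.
\end{proof}

\subsection{Images of hyperplanes}
The following is a form of the packing and separation arguments of
\cite{FS}.

\begin{lemma}\label{lem:onto}
If $f$ maps a hyperplane $H$ into a uniform neighborhood of a hyperplane
$H'$, then $f(H)$ is at uniform Hausdorff distance from $H'$. The images of
the two halfspaces of $H$ are at uniform Hausdorff distance from the two
halfspaces of $H'$.
\end{lemma}

\begin{proof}
Use coefficients in $\bbZ_2$. Approximate $f|_H$ by a continuous map
$\phi:H\to H'$, and let $U$ be the smallest subcomplex containing its
image. A quasi-inverse gives a continuous map $\psi:U\to H$ with $\psi\phi$
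at bounded distance from the identity, hence properly homotopic to it.
Therefore $U$ has nonzero locally finite homology in degree $n-1$. As $H'$
is a connected $(n-1)$-manifold, $U=H'$.

A closed CAT($0$) metric neighborhood $V$ of $H$ is properly homotopy
equivalent to $H$. By duality,
$\widetilde H_0(X-V)\cong H_c^{n-1}(V)\cong\bbZ_2$, so $X-V$ has one
component in each halfspace. When $V$ is large, each component is mapped
into one halfspace of $H'$. These halfspaces differ because $f$ is coarsely
onto.
\end{proof}

\begin{proposition}\label{prop:long}
There is a bijection $\Phi$ between the long hyperplanes of $X$ and of $X'$
such that $f(H)$ is at uniform Hausdorff distance from $\Phi H$. It extends
to halfspaces, and it preserves crossing and inclusion.
\end{proposition}

\begin{proof}
It suffices to map each long hyperplane into a uniform neighborhood of a
long hyperplane. The rest follows from Lemmas~\ref{lem:diverge} and
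\ref{lem:onto}, applied to $f$ and to a quasi-inverse.

\emph{Step 1: $H$ has type $3$.} Through each vertex $y$ of its carrier
choose a block $S_y$ having a copy of $\ell_H$ as a factor. The cores of
the blocks $S'_y$ given by Proposition~\ref{prop:block} all coarsely
contain $f(\ell_H)$. In one of these cores choose a line $\ell'=F(x',Q')$
to which $f(\ell_H)$ has unbounded projection. Infinitely many hyperplanes
of $\ell'$ cross each of the other cores. By Lemma~\ref{lem:parallel},
every $S'_y$ has a factor parallel to $\ell'$. So $f(H)$ lies in a uniform
neighborhood of $R(x',Q')$.

If a side of $Q'$ is a diagonal, then this region lies in the carrier of
the corresponding hyperplane $H'$, and $f(H)\sim H'$ by
Lemma~\ref{lem:onto}. By Lemma~\ref{lem:diverge} there is exactly one such
side. Thus $H'$ has type $3$. This defines $\Phi$ on the hyperplanes of
type $3$, preserving crossing and disjointness.

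\emph{Step 2: $H$ has label $I|I^c$ with $|I|,|I^c|\geq4$.} For a vertex
$x$ of its carrier, let $\cA_x$ and $\cB_x$ be the sets of hyperplanes of
type $3$ at $x$ with triples in $I$ and in $I^c$, respectively. Refining
successively as in Lemma~\ref{lem:span}, we see that a split compatible
with all these triples is either $I|I^c$ or cuts off the middle pair of a
half with four elements. So the carriers of the members of
$\cA_x\cup\cB_x$ intersect in a cube.

Let $\cA$ and $\cB$ be the unions of these sets over a finite connected set
of vertices of the carrier, containing a fixed vertex $x_0$. Every member
of $\cA$ crosses every member of $\cB$. Each $\cA_x$ is connected under
disjointness, since consecutive triples overlap. For adjacent $x,y$, either
$\cA_x$ and $\cA_y$ have a common member, or the hyperplane between $x$ and
$y$ separates a member of one from a member of the other. Hence $\cA$, and
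likewise $\cB$, is connected under disjointness. The same statements hold
for $\Phi\cA$ and $\Phi\cB$.

Take a minimal finite convex subcomplex crossed by all members of
$\Phi\cA\cup\Phi\cB$. By minimality and the Helly property, any other
hyperplane crossing it separates two members, necessarily of the same
family. So it is a product of two irreducible complexes, one for each
family. By Lemma~\ref{lem:span}(iii), some long hyperplane $H'$ crosses
every member of both families.

Let $x$ be in our finite set, and let $p$ be the gate of $f(x)$ in the
carrier of $H'$. Like $f(x)$, the point $p$ is uniformly close to each
member of $\Phi(\cA_x\cup\cB_x)$. Its image under a quasi-inverse is
therefore uniformly close to the cube above. Hence $f(x)$ is uniformly
close to $H'$. Only finitely many hyperplanes are this close to $f(x_0)$,
so one $H'$ serves for an exhaustion of the carrier.
\end{proof}

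\section{Rigidity up to shearing}\label{s:rigid}

\subsection{Chambers}
A \emph{chamber} is a subcomplex $X(x,\Lambda)$, where $\Lambda$ is the set
of splits of type $2$. Two vertices lie in the same chamber if and only if
no long hyperplane separates them. On a chamber the labeled polygon is
constant. Number its vertices by $\bbZ/N$, and say that a short edge has
\emph{index $i$} if its diagonal cuts off the vertex $i$. This diagonal
overlaps exactly the diagonals ending at $i$. So the chamber is the Davis
complex of the right-angled Coxeter group with generators $s_i$, in which
$s_i$ and $s_j$ commute unless $j=i\pm1$.

Fix a vertex $x$ of $X$, and consider the halfspaces $\Phi h$, where $h$
runs over the long halfspaces containing $x$. They meet pairwise, and all
but finitely many contain $f(x)$. The gate of $f(x)$ in the intersection of
the exceptional ones lies in all of them, by the Helly property. So they
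intersect in a chamber $C'$, which depends only on the chamber of $x$. Let
$P'$ be its polygon.

Write $H_d$ for the hyperplane at $x$ with long diagonal $d$. No long
hyperplane separates $C'$ from $\Phi H_d$. So the carrier of $\Phi H_d$
meets $C'$, and its label is a long diagonal $\theta(d)$ of $P'$.

\begin{lemma}\label{lem:dihedral}
The map $\theta$ is induced by an isomorphism $P_x\to P'$.
\end{lemma}

\begin{proof}
Let $H$ have label $I|I^c$. A hyperplane crossing $H$ is \emph{inside $I$}
if its label has a half properly contained in $I$. It is inside exactly one
of $I$ and $I^c$, and hyperplanes inside different halves cross.

The long diagonals at $x$ inside an interval $I$ are connected under
overlap: consecutive triples overlap, and every larger proper subinterval
overlaps a triple. So if long hyperplanes $K,K'$ at $x$ are inside the same
half for $H_d$, their images are inside the same half for $\Phi H_d$. If
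they are inside different halves, then the three images cross pairwise and
so are at a common vertex. The same argument for $\Phi^{-1}$ shows that
$\Phi K,\Phi K'$ are inside different halves.

Now let $I$ be an interval of sides of $P_x$ with $3\leq|I|\leq N-3$, cut
off by $d$. If $|I|\geq4$, let $\theta(I)$ be the half of $\theta(d)$
inside which lie the images of the long hyperplanes at $x$ inside $I$. If
$|I|=3$, put $\theta(I)=\theta(I^c)^c$. By the preceding paragraph,
\[\theta(I^c)=\theta(I)^c,\qquad
I\subsetneq J\ \Longrightarrow\ \theta(I)\subsetneq\theta(J).\]
Every $I$ belongs to a chain of intervals of sizes $3,\ldots,N-3$, so
$\theta$ preserves size.

Orient both polygons. A \emph{forward step} adds a side at the front of an
interval or deletes one at the back. It moves the midpoint by $1/2$ in
$\bbR/N\bbZ$. The map $\theta$ takes a forward step to a forward or a
backward step. Consider the $N$ forward steps
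\[[1,3],\ [1,4],\ [2,4],\ [2,5],\ [3,5],\ [3,6],\ [4,6],\ [4,7],\ \ldots,\
[4,N].\]
Their images lead from an interval to its complement, so they move the
midpoint by $N/2$ modulo $N$. Hence they all have the same direction. The
rotation of this sequence by one side shares a step with it, so the
direction is the same for all its rotations. Thus $\theta$ agrees on
triples with an isomorphism of polygons. Each $I$ is a union of triples and
$\theta$ preserves size, so they agree on all $I$.
\end{proof}

\begin{lemma}\label{lem:vertex}
The carriers of the $\Phi H_d$ intersect in a single vertex $g(x)$, which
lies in $C'$.
\end{lemma}

\begin{proof}
Identify $P'$ with $P_x$ by Lemma~\ref{lem:dihedral}. For a long diagonal
$ij$, let $F_{ij}$ be the intersection of $C'$ with the carrier of
$\Phi H_{ij}$. It is a coset of the subgroup generated by the $s_k$ with
$k\neq i,j$. Let $U_i$ be the coset of $\langle s_k:k\neq i\rangle$ that
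contains it. This does not depend on $j$, because $ij$ and $ik$ are
compatible and so $F_{ij}$ meets $F_{ik}$ by the Helly property. We have
$F_{ij}=U_i\cap U_j$.

We show that the convex sets $U_i$ meet pairwise. This is known when $ij$
is long. Since $N\geq7$, the diagonals from $i$ and from $i+1$ to $i+4$ are
long and compatible. So $U_i$ meets $U_{i+1}$.

Suppose $U_i$ misses $U_{i+2}$, and partially order the hyperplanes of $C'$
between them by separation, starting from $U_i$. Minimal ones have index
$i$ and maximal ones have index $i+2$. A maximal one therefore has an
immediate predecessor, whose index is $i+1$ or $i+3$. But $U_{i+1}$ and
$U_{i+3}$ each meet both $U_i$ and $U_{i+2}$, so the predecessor crosses
both of them. This is impossible, as no hyperplane of index $k$ crosses
$U_k$.

By the Helly property the $U_i$, and hence the $F_{ij}$, have a common
vertex. It is the whole intersection of the carriers, because every
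diagonal overlaps a long one.
\end{proof}

\subsection{The rigidity theorem}

\begin{theorem}\label{thm:rigid}
Every quasi-isometry $f:X\to X'$ of associahedral tilings of dimension
$n\geq4$ is at bounded distance from a unique shear isomorphism $g$. The
distance and the shears are bounded in terms of $X$, $X'$ and the constants
of $f$. Conversely, every bounded shear isomorphism is a quasi-isometry.
\end{theorem}

\begin{proof}
Define $g$ by Lemma~\ref{lem:vertex}. The long hyperplanes at $g(x)$ are
exactly the images of those at $x$, so $\Phi^{-1}$ gives an inverse to $g$.
Since $f(x)$ is uniformly close to each $\Phi H_d$, it is uniformly close
to $g(x)$. Any shear isomorphism at bounded distance from $f$ induces
$\Phi$, by Lemma~\ref{lem:diverge}, and so equals $g$. It remains to see
what $g$ does to edges.

\emph{Short edges.} Let $xy$ have index $i$, and keep the notation of
Lemma~\ref{lem:vertex}. Then $g(y)\in F_{jk}$ for every long diagonal $jk$
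not ending at $i$. Each $j\neq i$ is an endpoint of such a diagonal. Hence
$g(y)\in\bigcap_{j\neq i}U_j$, that is, $g(y)=g(x)s_i$. So $g$ maps
chambers isomorphically to chambers, compatibly with the maps $\theta$.

\emph{Long edges.} Let $xy$ be dual to $H$, and let $z$ be the neighbor of
$g(x)$ across $H'=\Phi H$. The vertices $z$ and $g(y)$ lie in one chamber.
Moreover, $H'$ and all the long hyperplanes at $z$ crossing $H'$ are also
at $g(y)$. So $g(y)=zw$, with $w$ in the group $W_0$ generated by those
$s_i$ for which $i$ is an endpoint of none of these diagonals at $z$. These
$i$ are the two inner vertices of an arc of three sides cut off by the
diagonal of $H'$, and the middle vertex of an arc of four sides.

Suppose $i$ is such a middle vertex, so that $s_{i+1}\notin W_0$. Apply the
same reasoning to the edge $x_1y_1$, opposite to $xy$ in a square, for
which $z$ is replaced by $zs_{i+1}$. Then $g(y_1)\in zs_{i+1}W_0$ is
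adjacent to $zw$ in the chamber. This forces $s_{i+1}ws_{i+1}\in W_0$, so
$w$ does not involve $s_i$. Therefore $g(y)=z$ if $H$ has type at least
$4$. If $H$ has type $3$, then $g(y)$ lies on the copy of $\ell_{H'}$
through $z$.

\emph{The shear is constant along $H$.} Let $H$ have type $3$, and let $t'$
be the $\ell_{H'}$-coordinate on the carrier of $H'$. We claim that
$t'\circ g$ is constant along each edge in the direction of $Z_H$. If the
edge does not have type $3$, its image is an edge in the direction of
$Z_{H'}$. If it is dual to a hyperplane $K$ of type $3$, the images of its
endpoints are joined by an edge dual to $\Phi K$ and a path in
$\ell_{\Phi K}$. These also lie in the direction of $Z_{H'}$, because the
triples of $\Phi K$ and $H'$ are disjoint. This proves the claim.

So on each side of $H$, the map $t'\circ g$ is given by an isomorphism
$\ell_H\to\ell_{H'}$. Since $g$ is uniformly close to $f$, the two
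isomorphisms are uniformly close. They therefore differ by a translation
$u(H)$ of uniformly bounded length, and $g$ is an isomorphism $X^u\to X'$.
The converse is contained in Lemma~\ref{lem:shear}.
\end{proof}

\subsection{Groups quasi-isometric to a tiling}

\begin{theorem}\label{thm:action}
A finitely generated group $G$ quasi-isometric to an associahedral tiling
$X$ of dimension $n\geq4$ acts properly and cocompactly on $X^c$ for some
bounded $c$.
\end{theorem}

\begin{proof}
After a bounded shearing we may assume that all hyperplanes of type $3$ are
untwisted. By Theorem~\ref{thm:rigid}, the quasi-action of $G$ on $X$ is
uniformly close to an action by shear isomorphisms. An element $g$ carries
$X^u$ to $X^{g\cdot u}$, where
\[(g\cdot u)(gH)=\pm u(H)+v_g(gH)\]
and the sign depends only on $g$ and $H$. The functions $v_g=g\cdot0$ are
bounded independently of $g$. They are even, since $X^{v_g}\cong X$ has no
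twisted hyperplanes of type $3$. Hence
\[c(H)=\tfrac12\bigl(\max_g v_g(H)+\min_g v_g(H)\bigr)\]
is bounded, integer-valued and fixed by $G$. So $G$ acts on $X^c$ by
automorphisms. The action is proper and cocompact because an orbit map is a
quasi-isometry.
\end{proof}

\section{The mock reflection groups}

\subsection{Schl\"afli symbols and framings}
We recall what is needed from \cite[\S\S5.4, 8.3--8.5]{DJS}. Number the
vertices of a standard $N$-gon $0,\ldots,n+2$, and identify a proper
subinterval $T=[k,l]$ of $[1,n+1]$ with the diagonal from $k-1$ to $l+1$.
By a \emph{homogeneous framing} we mean an identification of every $P_x$
with the standard polygon, such that each edge is the same diagonal $T$ at
both ends and its gluing isomorphism $j_T$ depends only on $T$. The $j_T$
then determine the tiling up to isomorphism \cite[Proposition 5.4.5]{DJS}.

The symbol $\bm$ labels the edges of a Coxeter diagram on $[1,n+1]$. The
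tiling $X(\bm)$ has a homogeneous framing preserved by $A(\bm)$. If the
longest element of the subdiagram $T$ is not central, then $j_T$ reverses
the piece with vertices $k-1,\ldots,l+1$. Otherwise $j_T$ is the identity.
These maps preserve types, so $X(\bm)$ is an associahedral tiling in our
sense.

For $n\geq5$ the symbols are, up to reversal,
\[(3,\ldots,3),\qquad(4,3,\ldots,3),\qquad(4,3,\ldots,3,4),\]
together with the reducible spherical symbols in which every neighbor of a
$2$ is even. The latter have the form $(3^a,e_1,\ldots,e_r,3^b)$, with the
$e_i$ even and at least one equal to $2$. Moreover $e_1=4$ if $a>0$, and
$e_r=4$ if $b>0$.

A maximal run of $a$ consecutive $3$'s determines an \emph{arc} of $a+3$
consecutive vertices of the polygon. A long diagonal is twisted exactly
when its endpoints lie in the same arc. Let $\rho(\bm)$ be the unordered
list of those run lengths that are at least $2$. The possibilities are
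\[\emptyset,\qquad\{a\}\ \ (2\leq a\leq n),\qquad
\{a,b\}\ \ (2\leq a\leq b,\ a+b\leq n-3).\]
There are $n+\lfloor(n-5)^2/4\rfloor$ of them.

\subsection{The classification}
Dimensions $n\leq4$ are covered by Theorem~\ref{thm:low}.

\begin{theorem}\label{thm:class}
For symbols $\bm,\bm'$ of length $n\geq5$, the following are equivalent.
\begin{enumerate}
\item[(i)] $A(\bm)$ and $A(\bm')$ are commensurable.
\item[(ii)] $A(\bm)$ and $A(\bm')$ are quasi-isometric.
\item[(iii)] $\rho(\bm)=\rho(\bm')$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (i) implies (ii). Assume (ii). By Theorem~\ref{thm:rigid} and
Lemma~\ref{lem:shear}, a symmetry of the polygon matches the twisted
diagonals of type $\geq4$ for the two symbols. Runs of length $1$
contribute no such diagonals.

If $\rho=\{a,b\}$, then $N\geq10$. The $i\in\bbZ/N$ for which the diagonal
from $i$ to $i+4$ is twisted form two intervals, of sizes $a-1$ and $b-1$,
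and both gaps between them have size at least $4$. If $\rho=\{a\}$ and $D$
is the complement of the arc, then the untwisted $i$ form the set
$D\cup(D-4)$. This is empty, or one interval, or two intervals of size at
most $3$. Hence lists of length two can be recognized and recovered.
Finally, the number of twisted diagonals of type $\geq4$ is zero for
$\rho=\emptyset$, and for $\rho=\{a\}$ it is positive and strictly
increasing in $a$. This proves (iii).

Assume (iii). A run of length $1$ occurs only in a reducible symbol, where
all short $j_T$ are trivial. It gives one twisted diagonal $T$, of type
$3$, which is fixed by every $j_{T'}$ defined on it. So the edges framed by
$T$ are those dual to an invariant set of hyperplanes. Shear these by
Lemma~\ref{lem:equiv}. This replaces $j_T$ by the identity and leaves the
other gluing isomorphisms unchanged.

After doing this for both symbols, the nontrivial gluing isomorphisms are
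just the reversals within the arcs of the runs of length at least $2$. A
symmetry of the polygon matches these arcs. Indeed, a single arc can be
rotated, and when there are two they end at $0$ and $n+2$. So the two
sheared tilings are isomorphic. Subgroups of finite index in $A(\bm)$ and
$A(\bm')$ act faithfully and cocompactly on this tiling, which proves (i).
\end{proof}

\subsection{Quasi-isometric rigidity}

\begin{lemma}\label{lem:framing}
For $n\geq5$, the tiling $X(\bm)$ has a homogeneous framing in which $j_T$
is trivial for all short $T$.
\end{lemma}

\begin{proof}
The given framing has this property except for $(3,\ldots,3)$ and
$(4,3,\ldots,3)$. In these cases take the oriented side from $n+2$ to $0$
at one vertex, transport it by Lemma~\ref{lem:transport}, and reframe so
that it is the side from $n+2$ to $0$ everywhere. An untwisted edge now has
trivial gluing, and a twisted edge reverses the piece not containing this
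side. So it suffices to see that the same diagonals are twisted at every
vertex.

For $(3,\ldots,3)$, all long diagonals are twisted. For $(4,3,\ldots,3)$,
the twisted diagonals in the old framing are the long ones not ending at
$0$. In that framing, transport preserves the pair of sides oriented toward
$0$. Indeed, a twisted edge leaves both in the unreversed piece, and an
untwisted edge acts by the identity or by the reflection fixing $0$. So the
two framings always have the same vertex $0$.
\end{proof}

\begin{theorem}\label{thm:groups}
For $n\geq4$, each group $A(\bm)$ is quasi-isometrically rigid.
\end{theorem}

\begin{proof}
If $n=4$, we may assume $\bm=(2,2,2,2)$ by Theorem~\ref{thm:low}. So in all
cases $X=X(\bm)$ has a framing as in Lemma~\ref{lem:framing}. Suppose that
$X^u$ has no twisted hyperplanes of type $3$. It inherits a homogeneous
framing, in which $j_T$ is composed with the transposition of the diagonals
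of the quadrilateral for each twisted $T$ of type $3$, and the other $j_T$
are unchanged. These data do not depend on $u$, so all such $X^u$ are
isomorphic to one tiling $X^\circ$.

By Lemma~\ref{lem:equiv}, $A(\bm)$ is commensurable with $\Aut(X^\circ)$.
If $G$ is quasi-isometric to $A(\bm)$, then by Theorem~\ref{thm:action} its
quotient by a finite normal subgroup is a cocompact subgroup of some
$\Aut(X^c)$. By Lemma~\ref{lem:equiv} again, this quotient is commensurable
with $\Aut(X^\circ)$.
\end{proof}

\begin{corollary}\label{cor:cox}
For $k\geq7$, no Coxeter group is quasi-isometric to $J_k$.
\end{corollary}

\begin{proof}
Suppose $W$ is one, and discard its finite irreducible factors. By
Theorem~\ref{thm:action}, it acts properly and cocompactly on a tiling $X$
of dimension $n=k-2\geq5$ whose hyperplanes of type $\geq4$ are all
twisted.

Let $s$ be a Coxeter generator. Its centralizer acts cocompactly both on
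its wall in the Davis complex and on its fixed set in $X$. The wall has
points arbitrarily far from it on each side, so the fixed set coarsely
separates $X$. This set is convex, and the duality used in
Lemma~\ref{lem:onto} shows that it has dimension $n-1$. So $s$ either fixes
an $(n-1)$-cube pointwise or acts as a reflection on an $n$-cube.

A nontrivial involution of the polygon fixes at most $(n+1)/2<n-1$
compatible diagonals, and at most one diagonal of an invariant
triangulation. So $s$ cannot fix an $(n-1)$-cube, nor interchange two
coordinates of an $n$-cube. It is therefore the reflection in a hyperplane.
This reflection extends the gluing isomorphism. Hence the hyperplane is
untwisted, so of type at most $3$, and $s$ preserves labels.

Consider the right-angled Coxeter group generated by the splits of type
$\geq4$, with compatible splits commuting. Reading these labels along a
path from a base vertex defines a function $w$ from the vertices of $X$ to
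this group. A label-preserving automorphism multiplies $w$ on the left by a
constant. For $s$ the constant is $1$, since $s$ inverts an edge of type at
most $3$. So $w$ is $W$-invariant and takes finitely many values. But $w$
is injective along an infinite path of edges of type $4$ in which
consecutive labels overlap, and such paths exist.
\end{proof}

\subsection{Failure of rigidity in dimension $3$}
The $3$-dimensional examples are glued along tori from arithmetic
hyperbolic pieces, a case excluded from the classification in \cite{BN}.
Let $\Gamma=PGL_2(\bbZ[i])$, the rotation subgroup of the reflection group
of the $(3,4,4)$ simplex. It has one cusp, with group
$\Gamma_\infty=\{z\mapsto\epsilon z+c:\epsilon^4=1,\ c\in\bbZ[i]\}$. By
\cite[\S8.7]{DJS}, this simplex with its ideal vertex truncated is a
fundamental domain for the symmetries of the associahedron. So by
Theorem~\ref{thm:low}, every $3$-dimensional $A(\bm)$ is commensurable with
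the double $G_0=\Gamma*_{\Gamma_\infty}\Gamma$.

Put $\varpi=1+i$. The group $\Gamma$ fixes a vertex $o$ of the trivalent
Bruhat--Tits tree at $\varpi$, and it is transitive on each sphere about
$o$. A cusp point $\xi$ is an end of the tree. Let $b_\xi$ be the Busemann
function that vanishes at $o$ and decreases toward $\xi$. For
$g\in PGL_2(\bbQ(i))$, the translation lattice of $g\Gamma g^{-1}$ at $\xi$
is $\lambda$ times that of $\Gamma$, where
\[(**)\qquad\operatorname{val}_\varpi(\lambda)=b_\xi(go).\]
To see this, multiply $g$ on both sides by elements of $\Gamma$ so that
$\xi=\infty$ and $g(z)=\lambda z+\mu$.

Let $\Gamma'$ be the congruence subgroup of level $\varpi$. It fixes the
neighbors of $o$ and has three cusps, one for each branch at $o$. Its cusp
groups are isomorphic to $\Gamma_\infty$, with lattices $\varpi$ times
those of $\Gamma$.

Take the complete bipartite graph on two vertices of \emph{kind I} and
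three of \emph{kind II}, and attach a leaf to each vertex of kind II. Put a
truncated copy of $\bbH^3/\Gamma$ at each leaf, and one of $\bbH^3/\Gamma'$
at each other vertex. Glue their boundary components by
orientation-reversing similarities according to the edges. Let $G$ be the
fundamental group of the resulting closed orbifold.

\begin{theorem}\label{thm:three}
$G$ is quasi-isometric to $G_0$, but not commensurable with it. Hence no
$3$-dimensional $A(\bm)$ is quasi-isometrically rigid.
\end{theorem}

\begin{proof}
For a piece $v$ of a cover of the orbifold, let $r_v=0$ if $v$ lies over a
leaf, and $r_v=1$ otherwise. Given a vertex $s_v$ of the tree, put
$h_\xi(v)=b_\xi(s_v)-r_v$. Call a choice of vertices $s_v$ \emph{matched}
if $h$ has the same value on the two sides of each boundary component.

\emph{Step 1: the groups are quasi-isometric.} In the universal cover, take
$s_v=o$ for leaves. For the other pieces, allow $s_v$ to be any neighbor of
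$o$ whose branch is not attached to leaves. Then $h=0$ on both sides of
each boundary component of a leaf. On any other boundary component $h$ is
$0$ or $-2$, and either value can be obtained from either side. So a
matched choice can be made inductively along the tree of pieces.

Let $\Gamma_v=\Gamma$ for a leaf. Otherwise let $\Gamma_v=g\Gamma g^{-1}$,
where $go=s_v$ and $g$ is $z\mapsto\varpi z$ followed by an element of
$\Gamma$. At each cusp, the lattice of $\Gamma_v$ is $\varpi^h$ times that
of the edge group. So the gluings match the lattices of the $\Gamma_v$.
Move the horospheres a bounded distance, so that each piece becomes the
copy associated to $\Gamma_v$ of one fixed neutered space for $\Gamma$. The
gluings are now isometries that match the lattices, as they are for $G_0$.

The symmetries of the neutered space realize all lattice translations of a
horosphere, and all linear isometries of the lattice. As in \cite{BN}, we
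can therefore map the pieces isometrically to those for $G_0$, one at a
time, so that adjacent maps differ on their common horosphere by a
uniformly bounded translation. This gives a quasi-isometry.

\emph{Step 2: commensurability gives a matched choice on a finite cover.}
Suppose $G$ and $G_0$ are commensurable. Since $G_0$ is virtually
torsion-free, Waldhausen's theorem gives a closed $3$-manifold covering
both orbifolds, and its two torus decompositions agree. The commensurator
of $\Gamma$ is generated by $PGL_2(\bbQ(i))$ and complex conjugation. So by
Mostow--Prasad rigidity, the covering coming from $G_0$ places the group of
each piece $v$ in some $g_v\Gamma g_v^{-1}$ with $g_v\in PGL_2(\bbQ(i))$.
Put $s_v=g_vo$.

The degree of a torus over the cusp of $g_v\Gamma g_v^{-1}$ is
$2^{r_v}|\lambda|^{-2}$ times its degree over the edge orbifold of $G$.
Both degrees are the same from the two sides. Taking $2$-adic valuations
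and using $(**)$, we see that the choice is matched.

\emph{Step 3: no such choice exists.} Let $d_v$ be the distance from $o$ to
$s_v$, and let $\delta=\max(d_v-r_v)\geq0$. Call $v$ \emph{extremal} if it
attains the maximum. Then
\[-\delta-2\leq h_\xi(v)\leq\delta.\]
The upper bound is attained exactly when $v$ is extremal and $s_v$ is not
in the branch of $\xi$. The lower bound is attained exactly when $v$ is
extremal, $r_v=1$, and $s_v$ lies on the ray from $o$ to $\xi$.

Weight pieces and tori by their degrees over $\bbH^3/\Gamma$ and its cusp,
using the covering coming from $G$. A torus between kinds I and II has the
same weight from both sides. Let $a_{\rm I}$ and $a_{\rm II}$ be the total
weights of the extremal pieces of these kinds.

By transitivity on spheres, the tori with $h=-\delta-2$ carry the fraction
$1/(3\cdot2^\delta)$ of the weight of each such piece. They join extremal
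pieces of kinds I and II. Hence $a_{\rm I}=a_{\rm II}$. It also follows
that, for an extremal piece of kind II, $s_v$ is not in the branch attached
to leaves.

Counting the tori between kinds I and II with $h=\delta$ now gives
$\frac23a_{\rm I}=\frac13a_{\rm II}$. So $a_{\rm I}=a_{\rm II}=0$, and
every extremal piece is a leaf. But an extremal leaf has a torus with
$h=\delta$, and the piece of kind II across it is extremal. This is a
contradiction.

Finally, a finite normal subgroup of $G$ fixes the Bass--Serre tree, so it
is normal in $\Gamma$ and hence trivial. This gives the last assertion.
\end{proof}

\begin{corollary}
The cactus group $J_k$ is quasi-isometrically rigid if and only if
$k\neq5$.
\end{corollary}

\begin{proof}
For $k\leq4$ the group is finite, virtually cyclic or virtually a closed
hyperbolic surface group, and rigidity is classical. For $k\geq5$, apply
Theorems~\ref{thm:groups} and \ref{thm:three} to $A(3,\ldots,3)$.
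\end{proof}

\end{document}
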